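\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\title{Factors of i.i.d.\ and the Domino Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We ask which subshifts of finite type on $\Z^d$ can be sampled from independent random labels by a translation-equivariant rule.
  For $d = 1$ there is a simple criterion.
  We prove that for every $d \geq 2$ the problem is $\Sigma^1_1$-complete, both for general and for finitary factors of i.i.d.
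  So is the existence of a mixing, a weakly mixing or a totally ergodic measure.
  Hence none of these properties has an arithmetical characterization.
  The construction also yields a subshift of finite type that admits finitary factors of i.i.d., but none whose coding radius satisfies a computable, or even hyperarithmetical, tail bound.
\end{abstract}

\section{Introduction}

Subshifts of finite type are studied in two fields with rather different expectations.
In probability and distributed computing one hopes to classify the local constraints that can be satisfied by a randomized local procedure \cite{HSW,GR,BBLW}.
In the theory of tilings, most natural properties have turned out to be undecidable, and one asks how undecidable they are \cite{Berger,Harel,Westrick}.
We answer two questions that belong to both fields:
\begin{itemize}
\item how hard is it to tell, from a finite list of constraints, whether they can be satisfied by a factor of i.i.d., or by a finitary one?
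\item when a finitary factor exists, how far may it be forced to look?
\end{itemize}

A subshift of finite type (SFT), also called a locally checkable labeling problem, is the set of colorings of $\Z^d$ that avoid finitely many forbidden patterns.
A factor of i.i.d.\ produces such a coloring from independent random labels, by a rule that is the same at every site.
It is finitary if each site finds its color by inspecting the labels up to an almost surely finite distance, the coding radius.
Holroyd, Schramm and Wilson~\cite{HSW} began the systematic study of SFTs from this point of view.
They determined the SFTs on $\Z$ that admit a finitary factor, and showed that on $\Z^2$ the best tail of the coding radius is of tower type for proper $4$-colorings and of power type for proper $3$-colorings.
Greb\'ik and Rozho\v{n}~\cite{GR} identified finitary factors with randomized distributed algorithms that do not know the size of the network.
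Berlow, Bernshteyn, Lyons and Weilacher~\cite{BBLW} proved that some SFTs admit a factor of i.i.d.\ but no finitary one.

The two ends of this scale have low logical complexity.
The SFTs that admit tower tails are those that can be solved continuously (see~\cite{GR}).
They are characterized by the colorability of one of an explicit family of finite graphs~\cite{GJKS}, so they form a computably enumerable set, although an undecidable one~\cite{Brandt,GJKS}.
At the other end, an SFT carries an ergodic measure exactly when it is nonempty.
This is the domino problem, which is $\Pi^0_1$-complete~\cite{Berger}.
For the properties in between, we know of no earlier lower bound beyond the first level of the arithmetical hierarchy.
Analytical completeness is known for tiling problems of other kinds: the recurring domino problem~\cite{Harel}, topological completely positive entropy~\cite{Westrick}, and the existence of an aperiodic point when $d \geq 4$~\cite{CH}.

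Our first main result, Theorem~\ref{thm:complete}, is that for all $d \geq 2$ the existence of a finitary factor of i.i.d.\ in a given SFT is $\Sigma^1_1$-complete.
The same holds for general factors of i.i.d., and for mixing, weakly mixing and totally ergodic measures.
Thus no criterion that quantifies only over integers and finite patterns can characterize any of these properties, however many quantifiers it uses.
The reduction is exact.
Every computable tree gives a planar SFT whose finitary factors are precisely as hard to compute as the infinite branches of the tree (Theorem~\ref{thm:tree}).
For the points of an SFT the corresponding results are due to Myers~\cite{Myers} and Simpson~\cite{Simpson}.
There, compactness restricts one to binary trees, whereas our trees may branch infinitely.

Our second main result, Theorem~\ref{thm:slow}, is an SFT that admits finitary factors, but none with a hyperarithmetical bound on the tail of the coding radius.
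In particular all moments of the coding radius are infinite.
This answers open problem~(iv) of~\cite{HSW}; the other three problems there were treated in~\cite{GR}.

The main difficulty is that the hierarchical tilings in which one usually embeds computations are rigid, and carry no mixing measure at all.
We show that any regular Toeplitz tiling can be produced by a finitary factor once it may be stretched by a bi-Lipschitz map (Theorem~\ref{thm:toeplitz}).
Several ingredients come from earlier work.
Gangloff and Sablik~\cite{GS} distorted tilings in order to obtain topological gluing properties.
Nested regions with separated boundaries, known as toasts, are a standard way to build finitary factors~\cite{HSW,GR}.
Our hierarchy of lines is a variant of Robinson's~\cite{Robinson}.
Finally, we force certain regions to be finite through the classical obstruction to measurable $2$-colorings, which is also exploited in~\cite{BBLW}.

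We close with questions about moment conditions, about other groups, and about the scope of the stretching argument.

\section{Definitions}

We write $\|\cdot\|$ for the maximum norm on $\Z^d$, $B(u,r)$ for the closed ball in this norm, and $e_1, \dots, e_d$ for the standard basis.
Given a finite alphabet $A$, a \emph{configuration} is an element of $A^{\Z^d}$, and its \emph{shifts} are defined by $(\sigma_v x)_u = x_{u+v}$.
A \emph{pattern} is a map from a finite subset of $\Z^d$ to $A$, and its \emph{cylinder} is the set of configurations that extend it.
An \emph{SFT} is the set of configurations containing no translate of any pattern from a given finite list.
As an input to an algorithm, it is presented by this list and the alphabet.

By a \emph{measure on} an SFT $X$ we always mean a shift-invariant Borel probability measure.
It is \emph{totally ergodic} if it is ergodic under every finite-index subgroup of $\Z^d$.
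Mixing and weak mixing have their usual meanings.
For the purposes of computability, a measure is presented by an oracle that approximates the measure of any cylinder to any requested precision.

Let $\PP$ be the product of Lebesgue measures on $\Omega = [0,1]^{\Z^d}$.
A \emph{coding} into $X$, or factor of i.i.d., is a measurable map $F : \Omega \to X$, defined almost everywhere, that commutes with the shifts.
It is \emph{finitary} if there is an almost surely finite random variable $R$, a \emph{coding radius}, such that each event $\{R = r, \ F(\omega)_0 = a\}$ depends, up to a null set, only on the restriction of $\omega$ to $B(0,r)$.
A \emph{modulus} of $F$ is then a function $g : \N \to \N$ with $\PP(R > g(n)) \leq 2^{-n}$ for all $n$.
The law of a coding is mixing, so each of the following properties of $X$ implies the next:
\begin{enumerate}
\item[(P1)] $X$ admits a finitary coding;
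\item[(P2)] $X$ admits a coding;
\item[(P3)] $X$ carries a mixing measure;
\item[(P4)] $X$ carries a weakly mixing measure;
\item[(P5)] $X$ carries a totally ergodic measure.
\end{enumerate}

A set of integers is $\Sigma^1_1$ if it is defined by an arithmetical formula preceded by an existential quantifier over $\N^\N$.
Completeness refers to computable many-one reductions.
A \emph{tree} is a prefix-closed set of finite sequences of natural numbers, and a \emph{branch} is an infinite sequence all of whose prefixes lie in the tree.
The hyperarithmetical functions include the computable ones, and are closed under Turing reducibility and the jump $g \mapsto g'$.
We use three classical facts of Kleene and Kreisel, for which see~\cite{Rogers}.
\begin{enumerate}
\item[(K1)] There is a uniformly computable sequence of trees $(T_e)$ such that the set of $e$ for which $T_e$ has a branch is $\Sigma^1_1$-complete.
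\item[(K2)] Some computable tree has a branch, but no hyperarithmetical branch.
\item[(K3)] A nonempty subset of $\{0,1\}^\N$ that is $\Pi^0_1$ relative to $g$ has an element computable from $g'$.
\end{enumerate}

\section{Measures, parity and distortion}

\begin{lemma}
  \label{lem:upper}
  Each of the properties (P1)--(P5) is $\Sigma^1_1$.
\end{lemma}

\begin{proof}
  It is an arithmetical property of an oracle that it presents a measure on $X$.
  Mixing, weak mixing and ergodicity under $n\Z^d$ are expressed by limits, or Ces\`aro limits, of correlations of cylinders, so they are arithmetical as well.
  Every finite-index subgroup contains some $n\Z^d$, and (P3)--(P5) follow.

  Call a subset of $\Omega$ simple if it is a finite Boolean combination of sets $\{\omega_u < s\}$ with $s$ rational.
  Up to a null set, every measurable set is the limit of simple sets $S_n$ with $\PP(S_n \triangle S_{n+1}) \leq 2^{-n}$.
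  If the set depends only on the labels in a ball, the $S_n$ can be chosen to do so too.
  From such sequences one can compute the probability of any finite Boolean combination of shifts of their limits.

  A coding is described by the sets $\{F(\omega)_0 = a\}$, and a finitary coding by the sets $\{R = r, \ F(\omega)_0 = a\}$.
  In both cases the requirements are that the sets partition $\Omega$ up to null sets, and that every intersection of their shifts which spells a forbidden pattern is null.
  These conditions are arithmetical in the approximating sequences.
\end{proof}

\begin{lemma}
  \label{lem:parity}
  Let $Z$ be a shift-invariant Borel subset of a two-dimensional SFT, and let $f : Z \to \Z/2\Z$ be a Borel function with $f(\sigma_v x) = f(x) + v_1$ for all $x$ and $v$.
  Then $\mu(Z) = 0$ for every totally ergodic measure $\mu$.
\end{lemma}

\begin{proof}
  The sets $f^{-1}(0)$ and $f^{-1}(1)$ are disjoint and exchanged by $\sigma_{e_1}$, so each has measure at most $1/2$.
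  Both are invariant under $2\Z \times \Z$, so both are null.
\end{proof}

\begin{definition}
  A \emph{distortion} is a map $\phi : \Z^2 \to \Z^2$ such that
  \[
    \| \phi(u + e_i) - \phi(u) - 3 e_i \| \leq 1 \qquad \text{for all $u \in \Z^2$ and $i \in \{1,2\}$.}
  \]
  We associate with it the map $\Phi = \lfloor \phi / 7 \rfloor$, rounding each coordinate.
  For a two-dimensional SFT $Y$, let $D(Y)$ be the set of all configurations
  \[
    u \mapsto \big( \phi(u) \bmod 7, \ y_{\Phi(u)} \big),
  \]
  where $\phi$ is a distortion and $y \in Y$.
  We call $y$ the \emph{underlying configuration}.
\end{definition}

To keep the two copies of $\Z^2$ apart, we say that $\Phi$ maps \emph{sites} to \emph{cells}.

\begin{lemma}
  \label{lem:distortion}
  Every distortion $\phi$ has the following properties.
  \begin{enumerate}
  \item $\|u - u'\| \leq \|\phi(u) - \phi(u')\| \leq 5 \|u - u'\|$ for all sites $u, u'$.
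  \item $\Phi$ is surjective.
  \item If $H \subset \Z^2$ is invariant under $P\Z^2$ and has density $\delta$, then the proportion of sites $u \in [0,7P)^2$ with $\Phi(u) \in H$ is at most $25 \delta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Summing along a shortest lattice path shows that $\phi(u) - \phi(u')$ differs from $3(u-u')$ by a vector of norm at most $2\|u - u'\|$.
  This gives the first item.

  For a cell $t$, put $c = 7t + (3,3)$ and choose $u$ minimizing $\|\phi(u) - c\|_1$.
  Suppose that some coordinate of $\phi(u) - c$ has absolute value at least $4$.
  A unit step from $u$ in the appropriate direction reduces this absolute value by at least $2$, and changes the other coordinate by at most $1$.
  This contradicts minimality, so $\|\phi(u) - c\| \leq 3$ and $\Phi(u) = t$.

  By the first item, $\phi$ maps $[0,7P)^2$ injectively into a translate of $[0,35P)^2$.
  Such a translate contains exactly $25 \delta (7P)^2$ points $c$ with $\lfloor c/7 \rfloor \in H$.
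\end{proof}

\begin{lemma}
  \label{lem:sft}
  The set $D(Y)$ is an SFT that can be computed from $Y$.
  A point of $D(Y)$ determines the pair $(\phi, y)$ up to replacing it by $(\phi - 7t, \sigma_t y)$ with $t \in \Z^2$.
\end{lemma}

\begin{proof}
  We first require that the residues at $u + e_i$ and $u$ differ by $3e_i$ plus an error in $\{-1,0,1\}^2$, modulo $7$.
  The errors are then determined by the residues.
  Their signed sum around a unit square is divisible by $7$ and has norm at most $4$, so it vanishes.
  Hence the residues come from a distortion $\phi$, which is unique up to adding an element of $7\Z^2$.
  Moreover $\Phi(u) - \Phi(u')$ can be read from the residues in any square containing $u$ and $u'$.

  Next we require that sites with the same image under $\Phi$ carry the same symbol.
  Since $\Phi$ is surjective, this defines a unique configuration $y$.
  Finally we require that $y$ contain no forbidden pattern of $Y$.
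  The last two rules are local, because $\|u - u'\| \leq 7 \|\Phi(u) - \Phi(u')\| + 6$ by Lemma~\ref{lem:distortion}.
\end{proof}

\section{Finitary codings of distorted Toeplitz tilings}

\begin{definition}
  A configuration $y \in A^{\Z^2}$ is \emph{regular Toeplitz} if there are positive integers $P_0 \mid P_1 \mid \cdots$ and sets $E_0 \subset E_1 \subset \cdots$ with union $\Z^2$, such that $E_k$ and the restriction of $y$ to $E_k$ are invariant under $P_k \Z^2$, and the density of $E_k$ tends to $1$.
\end{definition}

\begin{theorem}
  \label{thm:toeplitz}
  Let $Y$ be a two-dimensional SFT containing a regular Toeplitz configuration $y$.
  Then there is a finitary coding into $D(Y)$ whose underlying configuration almost surely contains only patterns that occur in $y$.
  The coding can be evaluated by an algorithm with access to $y$, $(P_k)$ and $(E_k)$.
\end{theorem}

The coding builds larger and larger finite regions, each with its own system of coordinates in $y$.
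A region of rank $k$ commits to its coordinates only modulo $P_k$, which is enough to color most of its sites.
When it is absorbed by a larger region, the two systems will usually disagree.
We therefore surround each region in advance by many nested shells, and move its coordinates by at most one unit across each shell.
The shells go around all smaller regions, so earlier commitments are never disturbed.

\begin{proof}[Proof of Theorem~\ref{thm:toeplitz}]
  Put $Q_k = 7P_k$, $r_{-1} = 1$ and $r_k = 6 Q_k r_{k-1}$.
  Split the digits of each label $\omega_u$ into independent uniform labels $\omega_{u,0}, \omega_{u,1}, \dots$.
  A site $a$ is a \emph{seed of rank $k$} if $\omega_{a,k} > \omega_{u,k}$ for all other $u \in B(a, 10 r_k)$.
  Seeds of different ranks count as different seeds, even at the same site.
  The \emph{territory} of a seed $a$ of rank $\rk(a) = k$ is $U_a = B(a, 2r_k)$.
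  Two territories of rank $k$ are more than $6 r_k$ apart.

  Consider the intersection graph of the territories of rank less than $k$, and call the union of the territories in a connected component a \emph{$k$-cluster}.
  By induction, every $k$-cluster has diameter at most $5 r_{k-1}$.
  Indeed, there are no $0$-clusters.
  If the bound holds for $k$, then no $k$-cluster meets two territories of rank $k$.
  So a $(k+1)$-cluster is either a $k$-cluster, or a single territory of rank $k$ together with the $k$-clusters that meet it.
  Its diameter is at most $4 r_k + 10 r_{k-1} \leq 5 r_k$.

  For a seed $a$ of rank $k$ and $0 \leq i < Q_k$, the \emph{shell} $S_a^i$ is the union of the ball $B(a, r_k + 6 i r_{k-1})$ and all $k$-clusters that meet this ball.
  The \emph{core} of $a$ is $C_a = S_a^0$.
  By construction,
  \begin{equation}
    \label{eq:nested}
    \text{if $\rk(c) < \rk(a)$ and $U_c$ meets $S_a^i$, then $U_c \subset S_a^i$.}
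  \end{equation}
  All sites within distance $1$ of $S_a^i$ lie in $B(a, r_k + 6(i+1) r_{k-1})$.
  Hence they lie in $U_a$, and in every later shell of $a$.

  \begin{claim}
    \label{cl:edge}
    For any two adjacent sites, at most one shell contains exactly one of them.
  \end{claim}

  \begin{proof}
    Among the shells separating the two sites, choose $S_a^i$ with $\rk(a)$ minimal, and then with $i$ minimal.
    Both sites lie in $U_a$ and in every later shell of $a$.
    The shells of other seeds of the same rank are disjoint from $U_a$.
    By~\eqref{eq:nested}, a shell of higher rank contains both sites or neither.
  \end{proof}

  The probability that $B(0, r_k/2)$ contains a seed of rank $k$ is
  \[
    \frac{|B(0,r_k/2)|}{|B(0,10r_k)|} \geq \frac{1}{400},
  \]
  and these events are independent for different $k$.
  The core of such a seed contains $B(0,r_k/2)$.
  Almost surely, therefore, every finite set is contained in cores of arbitrarily high rank, and we assume this from now on.
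  The \emph{parent} of a seed $a$ is the seed $b$ of least rank such that $\rk(b) > \rk(a)$ and $a \in C_b$.

  We will give each seed $a$ of rank $k$ a vector $m_a \in \{0, \dots, Q_k - 1\}^2$.
  It defines a function $w_a : \Z^2 \to \Z^2$ by
  \[
    w_a(u)_j = \big| \{ 0 \leq i < (m_a)_j \;|\; u \in S_a^i \} \big|, \qquad j \in \{1,2\}.
  \]
  This function equals $m_a$ on $C_a$, vanishes outside $U_a$, and is constant on every territory of lower rank.
  If $b$ is the parent of $a$, we require
  \begin{equation}
    \label{eq:offset}
    m_a \equiv 3(b - a) - \sum_{k < \rk(c) < \rk(b)} w_c(a) \pmod{Q_k}.
  \end{equation}

  \begin{claim}
    \label{cl:local}
    The equations~\eqref{eq:offset} have a unique solution.
    If $b$ is a seed of rank $l$, then $C_b$ and the functions $w_a$ of all seeds $a \in C_b$ of rank less than $l$ are determined by the labels in $B(b, 12 r_l)$.
  \end{claim}

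  \begin{proof}
    Let $\mathcal{F}$ be the finite set of seeds of rank less than $l$ in $C_b$.
    By~\eqref{eq:nested}, it contains every seed of rank less than $l$ whose territory meets $C_b$.
    So for $a \in \mathcal{F}$, the parent of $a$ lies in $\mathcal{F} \cup \{b\}$.
    Likewise, every seed $c$ in the sum~\eqref{eq:offset} for $a$ with $a \in U_c$ lies in $\mathcal{F}$, and the other terms vanish.
    These seeds have higher rank than $a$, so the equations for $\mathcal{F}$ are solved uniquely by downward induction on the rank.
    Every finite set of seeds is contained in some such $\mathcal{F}$, which gives the first assertion.
    The computation uses only the seeds of rank at most $l$ in $U_b$, which gives the second.
  \end{proof}

  The coordinates of a seed $b$ are given by
  \[
    \phi_b(u) = 3(u - b) + \sum_{\rk(c) < \rk(b)} w_c(u), \qquad \Phi_b = \lfloor \phi_b / 7 \rfloor.
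  \]
  At each site the sum has finitely many nonzero terms, and $\phi_b$ is a distortion by Claim~\ref{cl:edge}.

  \begin{claim}
    \label{cl:agree}
    If $u \in C_a \cap C_b$ and $k = \rk(a) < \rk(b)$, then $\phi_a(u) \equiv \phi_b(u) \pmod{Q_k}$.
  \end{claim}

  \begin{proof}
    Suppose first that $b$ is the parent of $a$.
    The only territory of rank $k$ containing $u$ is $U_a$, and the functions $w_c$ of higher rank are constant on $U_a$.
    Hence
    \[
      \phi_b(u) - \phi_a(u) = 3(a - b) + m_a + \sum_{k < \rk(c) < \rk(b)} w_c(a),
    \]
    which is divisible by $Q_k$ by~\eqref{eq:offset}.
    In general $a \in C_b$ by~\eqref{eq:nested}.
    As in the proof of Claim~\ref{cl:local}, taking successive parents leads from $a$ to $b$.
    The cores increase along the way, and $Q_k$ divides all later moduli.
  \end{proof}

  Say that a seed $b$ of rank $k$ \emph{settles} a site $u$ if $u \in C_b$ and $\Phi_b(u) \in E_k$.
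  In that case put
  \begin{equation}
    \label{eq:output}
    F(\omega)_u = \big( \phi_b(u) \bmod 7, \ y_{\Phi_b(u)} \big).
  \end{equation}
  By Claim~\ref{cl:agree}, every seed of higher rank whose core contains $u$ also settles $u$, and gives the same value.
  So~\eqref{eq:output} does not depend on $b$.
  The whole construction commutes with the shifts.

  Let $1 - \delta_k$ be the density of $E_k$.
  The square $[0,Q_k)^2$ lies in the core of some seed $b$ of rank at least $k$, and $b$ settles each site $u$ of the square with $\Phi_b(u) \in E_k$.
  By Lemma~\ref{lem:distortion}, the proportion of sites in the square that are settled by no seed is at most $25 \delta_k$.
  By stationarity, the origin is unsettled with probability at most $25 \delta_k$.
  This holds for all $k$, so almost surely every site is settled.

  Consequently, every finite set of sites is settled by a single seed $b$.
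  On that set $F(\omega)$ agrees with the point of $D(Y)$ defined by $(\phi_b, y)$.
  Hence $F(\omega) \in D(Y)$, and all patterns of its underlying configuration occur in $y$.
  To evaluate $F(\omega)_0$, we look for a seed of rank $k$ that settles the origin, for $k = 0, 1, 2, \dots$ in turn.
  By Claim~\ref{cl:local}, the $k$th attempt needs only finitely many comparisons of labels in $B(0, 14 r_k)$.
  So $F$ is finitary and can be evaluated as stated.
\end{proof}

\section{Existence of codings for general SFTs}

\begin{theorem}
  \label{thm:complete}
  For every $d \geq 2$, each of the properties (P1)--(P5) of $d$-dimensional SFTs is $\Sigma^1_1$-complete.
\end{theorem}

The lower bounds all come from one planar construction.

\begin{theorem}
  \label{thm:tree}
  From a program deciding a tree $T$, one can compute a two-dimensional SFT $X_T$ with the following properties.
  \begin{enumerate}
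  \item If $T$ has a branch, then $X_T$ admits a finitary coding, which can be evaluated by an algorithm with access to the branch.
  \item If $\mu$ is a totally ergodic measure on $X_T$, then $T$ has a branch that is computable from $\mu$.
  \end{enumerate}
\end{theorem}

The plan is to interleave infinitely many copies of the plane, called levels.
Each level may be divided into squares, in which a Turing machine checks one step of a branch of $T$.
We cannot bound the size of the squares, since the branch may grow arbitrarily fast.
So local rules cannot exclude a level whose squares are infinite, and on which nothing is checked.
We exclude it by ergodicity instead.
After distorting the whole picture, we let each square keep track of the parity of the first coordinate of the \emph{sites} that it occupies.
A finite square can choose this parity by itself, while an infinite one contradicts Lemma~\ref{lem:parity}.

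Several rules below compare a cell with the nearest cell of a specified kind to its left or below it.
We make such a rule local by giving every cell a \emph{register}.
The register is overwritten with the relevant data at cells of the specified kind, and is copied along the row or column at all other cells.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
  Fix a computable bijection between finite sequences and positive integers.
  Write $n \prec n'$ if $n'$ codes an element of $T$ that extends the sequence coded by $n$ by one entry.
  A \emph{chain} is an infinite sequence $n_0 \prec n_1 \prec \cdots$.
  Every branch of $T$ computes a chain, and every chain computes a branch.
  We construct an SFT $W$ describing one level, then an SFT $Y$ that interleaves the levels, and finally $X_T$.

  A \emph{grid} consists of three sets $I, J, K \subset \Z$, displayed by marking the columns $i \in I$, the rows $j \in J$ and the diagonals $i - j \in K$.
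  It obeys two rules.
  First, no cell lies on exactly two marked lines.
  Second, if $i < i'$ are successive marked columns, then every row meets a marked diagonal in a column of $(i, i']$, and the same holds with rows and columns exchanged.
  With registers for the second rule, grids form an SFT.

  A grid is \emph{degenerate} if $|I|, |J| \leq 1$.
  Otherwise $K$ is nonempty by the second rule.
  The first rule says that $I - K \subset J$, $J + K \subset I$ and $I - J \subset K$.
  So $J = I - c$ for each $c \in K$, and in particular $|I| \geq 2$.
  For $i, i', i'' \in I$ we have $i'' - c \in J$ and $i' - (i - c) \in K$, whence $i'' + i' - i \in I$.
  Thus $I$ and $J$ are cosets of $n\Z$ for a single $n \geq 1$, the \emph{mesh} of the grid.
  Conversely, $I = J = K = n\Z$ is a grid of mesh $n$.

  A configuration of $W$ has a \emph{fine} grid, a \emph{coarse} grid, an \emph{input bit} in every cell, and a computation layer.
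  Let $M$ be a deterministic Turing machine whose tape cells initially show two bits: whether they lie in a fine column, and the input bit.
  The machine finds the distance $n$ between the first two fine columns on its tape, and the distance $s$ between the first two input bits equal to $1$.
  It accepts if $s$ is even and $n \prec s/2$, and then stays idle.

  The computation layer is a space-time diagram of $M$, encoded by the usual local rules~\cite{Robinson} and restarted in every coarse square.
  That is, each row just above a coarse row holds a fresh tape, with a head in the initial state just to the right of each coarse column and no other heads.
  No head may pass between a coarse column and the next column to its right, and only accepting heads may appear on a coarse row.
  Passing to a higher block presentation, we assume that $W$ is defined by allowed pairs of adjacent symbols.

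  \begin{claim}
    \label{cl:level}
    If the coarse grid of $w \in W$ is not degenerate, then its fine grid has a mesh $n$, and some row has two successive input bits equal to $1$ at distance $2n'$, where $n \prec n'$.

    Conversely, let $n \prec n'$ and let $L$ be a coset of $2n'\Z$.
    Then there are a multiple $N$ of $2nn'$ and an $N\Z^2$-invariant $w \in W$ with fine columns $n\Z$, with input bits equal to $1$ exactly on the columns of $L$, and with a coarse grid of mesh $N$.
  \end{claim}

  \begin{proof}
    In a finite coarse square, the rules force a run of $M$ that accepts without leaving the square.
    This gives the first part.
    For the second, run $M$ on the infinite periodic tape that starts at column $1$.
    It accepts, so we may take for $N$ any multiple of $2nn'$ exceeding the time and space that it uses, and put the coarse grid on $N\Z$.
  \end{proof}

  We now interleave the levels.
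  Let $\nu$ be the $2$-adic valuation, and let $\alpha, \beta$ be $2$-adic integers.
  Give column $i$ the \emph{level} $\nu(i - \alpha)$, and row $j$ the level $\nu(j - \beta)$.
  At most one column and one row have infinite level.
  The \emph{standard tick} of a row of finite level $k$ at column $i$ is $2^{1-k}(i - \alpha) \bmod 8$ if $2^{1-k}(i-\alpha)$ is a $2$-adic integer, and the blank symbol $*$ otherwise:
  \[
    \begin{array}{l|ccccc}
      \text{level of the column} & \leq k-2 & k-1 & k & k+1 & \geq k+2 \\ \hline
      \text{tick of the row} & * & \text{odd} & 2 \text{ or } 6 & 4 & 0
    \end{array}
  \]
  Standard ticks of columns are defined in the same way, using $\beta$.

  Each cell of $Y$ has a row tick $h$ and a column tick $h'$, both in $\Z/8\Z \cup \{*\}$.
  A cell with $h, h' \in \{2,6\}$ is a \emph{node}.
  The ticks obey the following rules.
  \begin{enumerate}
  \item[(Y1)] The cells carry coordinates $(\bar\imath, \bar\jmath) \in (\Z/4\Z)^2$, which increase by one to the right and upward, respectively.
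    If $\bar\jmath$ is odd then $h = 2\bar\imath$, and if $\bar\imath$ is odd then $h' = 2\bar\jmath$.
  \item[(Y2)] In a row with $\bar\jmath$ even, successive nonblank values of $h$ increase by one.
    The same holds for $h'$ in a column with $\bar\imath$ even.
  \item[(Y3)] In a cell that is not a node, either one tick is odd and the other is $4$, or one is $*$ and the other is $0$.
  \item[(Y4)] Successive nodes of a column have the same $h$, and successive nodes of a row have the same $h'$.
  \end{enumerate}
  If $\alpha, \beta \notin \Z$, then the standard ticks and the coordinates $(i - \alpha, j - \beta) \bmod 4$ satisfy these rules.

  \begin{claim}
    \label{cl:ticks}
    In every configuration satisfying (Y1)--(Y4), there are $\alpha$ and $\beta$ for which all rows and columns of finite level have their standard ticks.
    For each $k$, the residues of $\alpha$ and $\beta$ modulo $2^k$ can be computed from any sufficiently large square pattern.
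  \end{claim}

  \begin{proof}
    We determine $\alpha$ and $\beta$ modulo $2^{k+2}$ by induction on $k$, so that all lines of level at most $k$ are standard.
    For $k = 0$ this is (Y1).
    Assume it for $k$.
    The known residues determine which lines have level $k+1$, so consider a row of this level.

    Columns of level less than $k$ have tick $0$ on this row, and columns of level $k$ have tick $4$.
    By (Y3), the tick of the row is blank at the former and odd at the latter.
    Between two successive columns of level $k$ there is exactly one column of higher level, and by (Y2) the row has an even tick there.
    The same reasoning applies to the columns of level $k+1$.
    So where two lines of level $k+1$ cross, both ticks are even, and the cell is a node by (Y3).

    Thus the row has nonblank ticks exactly at the columns $i \equiv \alpha \pmod{2^k}$.
    These ticks increase by one, and they equal $2$ or $6$ at the columns of level $k+1$.
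    They are therefore standard for exactly one of the two lifts of $\alpha$ modulo $2^{k+3}$, and the lift can be read from any node of the row.
    By (Y4), all rows of level $k+1$ give the same lift.
    The argument for $\beta$ is symmetric.
  \end{proof}

  In particular, the nodes on lines of level $k < \infty$ are exactly the crossings of two such lines.
  They form a coset of $2^{k+1}\Z^2$, which we identify with $\Z^2$ by translating and rescaling.
  To complete the definition of $Y$, we give every node a symbol of $W$, and every column a \emph{flag}, which is a bit repeated in all of its cells.
  \begin{enumerate}
  \item[(Y5)] The symbols at successive nodes of a row or column form an allowed pair of $W$.
  \item[(Y6)] The symbol at a node shows a fine column if and only if the flag of its column is $1$.
    Its input bit is $0$ if $h = 2$.
    If $h = 6$, its input bit equals the flag in the nearest cell to the left with $h = 4$.
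  \end{enumerate}

  Let $y \in Y$.
  By (Y5), its nodes of level $k$ carry a configuration $w^k \in W$.
  A column of level $k$ whose nodes have $h = 6$ lies $2^k$ cells to the right of a column of level $k+1$, and every column of level $k+1$ arises once in this way.
  So by (Y6), if the fine grid of $w^{k+1}$ has mesh $n'$, then the input bits of $w^k$ equal $1$ exactly on the columns in a coset of $2n'\Z$.
  Call level $k$ \emph{degenerate} if the coarse grid of $w^k$ is degenerate.

  \begin{claim}
    \label{cl:chain}
    If no level of $y \in Y$ is degenerate, then the meshes of its fine grids form a chain.
    Conversely, from any chain one can compute a regular Toeplitz configuration $y \in Y$ with no degenerate level, together with suitable sequences $(P_k)$ and $(E_k)$.
  \end{claim}

  \begin{proof}
    The first assertion follows from Claim~\ref{cl:level} and the preceding paragraph.

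    Given a chain $(n_k)$, take the standard ticks with $\alpha = \beta = 1/3$, so that all levels are finite.
    Among the columns of level $k$, flag those whose index lies in $n_k\Z$.
    Rule (Y6) then prescribes the input bits of level $k$, and Claim~\ref{cl:level} provides a matching configuration $w^k$ of some period $N_k$ divisible by $2 n_k n_{k+1}$.
    The contents of the registers are now determined, and we obtain $y \in Y$.

    Let $E_k$ be the set of cells whose row and column both have level at most $k$.
    Its density is $(1 - 2^{-k-1})^2$.
    The symbol in a cell of $E_k$, registers included, depends only on the coordinates modulo $4$, on the ticks of lines of level at most $k$, on $w^0, \dots, w^k$, and on the flags of columns of level at most $k+1$.
    All of these are invariant under $P_k\Z^2$, where $P_k = 2^{k+2} N_0 \cdots N_k$.
  \end{proof}

  For $y \in Y$, define a graph $G(y)$ on $\Z^2 \times \{1,2\}$ with three kinds of edges:
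  \begin{itemize}
  \item $(t,1)$ is joined to $(t + e_1, 1)$, unless $t$ is a node whose symbol shows a coarse column;
  \item $(t,2)$ is joined to $(t + e_2, 2)$, unless $t$ is a node whose symbol shows a coarse row;
  \item $(t,1)$ is joined to $(t,2)$ if $t$ is a node.
  \end{itemize}
  A path in $G(y)$ follows rows and columns and turns only at nodes, so it stays on one level.
  If level $k$ is not degenerate, each of its components is confined to a coarse square, and is finite.
  If it is degenerate, all of its nodes far enough to the north-east lie in a single component, which we call the \emph{main component} of the level.

  A point of $X_T$ is a point of $D(Y)$, given by a pair $(\phi, y)$, with two additional bits $p_1(u), p_2(u) \in \Z/2\Z$ at every site $u$.
  We require that
  \[
    p_i(u) - p_{i'}(u') \equiv u_1 - u'_1 \pmod 2
  \]
  whenever $(\Phi(u), i)$ and $(\Phi(u'), i')$ are equal or adjacent in $G(y)$.
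  This rule is shift-invariant and concerns only sites at distance at most $13$.
  By Lemma~\ref{lem:sft}, $X_T$ is an SFT that can be computed from the program for $T$.
  Since $\Phi$ is surjective, the rule says exactly that
  \begin{equation}
    \label{eq:phase}
    p_i(u) = q(\Phi(u), i) + u_1 \pmod 2
  \end{equation}
  for a unique function $q$ that is constant on each component of $G(y)$.

  Suppose that $T$ has a branch.
  Take $y$ from Claim~\ref{cl:chain}, and apply Theorem~\ref{thm:toeplitz} to obtain a finitary coding into $D(Y)$.
  Let $y'$ be its underlying configuration.
  All patterns of $y'$ occur in $y$, and by Claim~\ref{cl:ticks} the lines of each finite level can be recognized in large patterns.
  So no level of $y'$ is degenerate.
  The cells on lines of level greater than $k$ form a $2^{k+1}\Z^2$-invariant set of density at most $2^{-k}$.
  By Lemma~\ref{lem:distortion} and stationarity, a given site is mapped into this set with probability at most $25 \cdot 2^{-k}$.
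  As $\Phi$ is surjective, almost surely $y'$ has no line of infinite level, and then all components of $G(y')$ are finite.

  For a site $u$ and $i \in \{1,2\}$, consider the component of $(\Phi(u), i)$.
  Only finitely many sites are mapped to the cells that it visits.
  Let $u^*$ be the lexicographically least of them, and put $p_i(u) = u_1 - u^*_1 \bmod 2$.
  This satisfies~\eqref{eq:phase} and commutes with the shifts.
  It can be evaluated by exploring the component, which takes finitely many evaluations of the coding into $D(Y)$.
  This proves the first item of the theorem.

  Now let $\mu$ be a totally ergodic measure on $X_T$.
  Let $Z_k$ be the shift-invariant Borel set of points whose level $k$ is degenerate.
  For $x \in Z_k$, let $f(x)$ be the value of $q$ on the main component of level $k$.
  By Lemma~\ref{lem:sft}, this does not depend on the choice of $(\phi, y)$.
  The point $\sigma_v x$ is given by the distortion $u \mapsto \phi(u+v)$, the same $y$, and the function $q + v_1$.
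  Hence $f(\sigma_v x) = f(x) + v_1$, and $\mu(Z_k) = 0$ by Lemma~\ref{lem:parity}.

  By Claim~\ref{cl:chain}, the fine meshes $(n_k)$ of $\mu$-almost every point form a chain.
  They are shift-invariant, so by ergodicity this chain is almost surely constant.
  To compute $n_k$ from $\mu$, search for a cylinder of positive measure in which one can identify two successive flagged columns of level $k$, and read off their distance.
  Such a cylinder exists by Claim~\ref{cl:ticks}, and every such cylinder gives the right value.
  This proves the second item.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
  The upper bounds are Lemma~\ref{lem:upper}.
  By Theorem~\ref{thm:tree}, the SFT $X_T$ has all of the properties (P1)--(P5) if $T$ has a branch, and none of them otherwise.
  With (K1), this settles the case $d = 2$.

  For $d > 2$, let $X'_T$ be the SFT whose restrictions to the planes $\Z^2 \times \{z\}$ are arbitrary points of $X_T$.
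  A finitary coding into $X_T$ can be applied in each plane separately, and a mixing measure on $X'_T$ has a mixing marginal on each plane.
  So each of (P1)--(P3) holds for $X'_T$ exactly when $T$ has a branch.

  Let $X''_T \subset X'_T$ be the SFT in which all the planes carry the same point.
  Then $\Z^d$ acts on $X''_T$ through its quotient $\Z^2$, and the resulting action is conjugate to $X_T$.
  Weak mixing and total ergodicity are the same for the two acting groups.
  So each of (P4) and (P5) holds for $X''_T$ exactly when $T$ has a branch.
\end{proof}

We remark that in the plane, the proof gives $\Sigma^1_1$-hardness of every property that follows from (P1) and implies (P5).
Examples are the existence of a measure that is mixing of all orders, or of one that is ergodic under every nonzero translation.

\section{Slow codings}

In this section we show that the existence of a finitary coding gives no effective control on its coding radius.

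\begin{theorem}
  \label{thm:slow}
  For every $d \geq 2$ there is a $d$-dimensional SFT that admits a finitary coding, but no finitary coding with a hyperarithmetical modulus.
  In particular, every coding radius $R$ of a finitary coding into this SFT satisfies $\mathbb{E}[\psi(R)] = \infty$ for all computable nondecreasing unbounded $\psi : \N \to \N$.
\end{theorem}

No computability assumption is made on the coding itself.
The idea is that a modulus confines its law to an effectively compact set of mixing measures.
Such a set has a simple element, and from that element we can compute a branch.

\begin{proof}
  Take $T$ as in (K2), and consider $X_T$ if $d = 2$ and $X'_T$ otherwise.
  This SFT admits a finitary coding.
  Let $F$ be any finitary coding into it, let $g$ be a modulus of $F$, and let $\mu$ be the law of the restriction of $F(\omega)$ to the plane $\Z^2 \times \{0\}$.

  Let $U$ and $V$ be cylinders of patterns with domain $[-m,m]^2$, and put $\epsilon = (2m+1)^2 2^{-n}$.
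  Let $U'$ be the event that the restriction lies in $U$ and that the coding radii at all sites of $[-m,m]^2$ are at most $g(n)$.
  Then $\mu(U) - \epsilon \leq \PP(U') \leq \mu(U)$, and $U'$ depends only on the labels in $B(0, m + g(n))$.
  Define $V'$ in the same way.
  If $v \in \Z^2$ and $\|v\| > 2m + 2g(n)$, then $U'$ and $\sigma_v^{-1} V'$ are independent.
  Both $\mu(U \cap \sigma_v^{-1} V)$ and $\mu(U)\mu(V)$ then lie between $\PP(U')\PP(V')$ and $\PP(U')\PP(V') + 2\epsilon$.
  Hence
  \begin{equation}
    \label{eq:rate}
    \big| \mu(U \cap \sigma_v^{-1} V) - \mu(U)\mu(V) \big| \leq (2m+1)^2 \, 2^{1-n}
    \quad \text{if $\|v\| > 2m + 2g(n)$.}
  \end{equation}

  Let $\mathcal{K}$ be the set of measures on $X_T$ that satisfy~\eqref{eq:rate} for all $m$, $n$, $U$, $V$ and $v$.
  It is nonempty, and all of its elements are mixing.
  Describe a measure by binary expansions of the measures of all cylinders.
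  Membership in $\mathcal{K}$, including additivity, invariance and the vanishing of forbidden cylinders, is then a $g$-computable list of non-strict polynomial inequalities with rational coefficients.
  The failure of such an inequality is witnessed by finitely many digits.
  So the descriptions form a nonempty subset of $\{0,1\}^\N$ that is $\Pi^0_1$ relative to $g$.

  By (K3), some measure in $\mathcal{K}$ is computable from $g'$.
  By Theorem~\ref{thm:tree}, so is some branch of $T$.
  Therefore $g$ is not hyperarithmetical.

  Finally, if $\mathbb{E}[\psi(R)] \leq C$ for a positive integer $C$, then by Markov's inequality $g(n) = \min \{ r \;|\; \psi(r) \geq C 2^n \}$ is a computable modulus, which is impossible.
\end{proof}

\section{Future directions}

Our reduction needs codings whose radius is allowed to be extremely large.
By the proof of Theorem~\ref{thm:slow}, any moment bound for a coding into $X_T$ forces $T$ to have an arithmetical branch.
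On the other hand, the SFTs that admit tower tails form a computably enumerable set.

\begin{question}
  What is the complexity of the set of two-dimensional SFTs that admit a finitary coding with $\mathbb{E}[R^s] < \infty$ for some $s > 0$?
\end{question}

The argument for (P1) and (P2) in Lemma~\ref{lem:upper} works on every finitely generated group with decidable word problem.
Our lower bound uses the geometry of the plane.

\begin{question}
  For which finitely generated groups is the existence of a finitary coding into a given SFT $\Sigma^1_1$-complete?
  Is this the case for nonabelian free groups?
\end{question}

Finally, Theorem~\ref{thm:toeplitz} uses periodicity to align a region with its parent by a displacement that is small compared to the size of the region.
We do not know how much of this assumption is needed.

\begin{question}
  For which two-dimensional SFTs $Y$ does $D(Y)$ admit a finitary coding?
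\end{question}

\end{document}
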